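\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A (Exact order of the error)}
\newtheorem*{thmB}{Theorem B (Motion through the shock)}
\def\eps{\varepsilon}\def\R{\mathbb R}\def\C{\mathbb C}\def\pp{\partial}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sH{\mathsf H}
\def\sM{\mathsf M}\def\sN{\mathsf N}\def\bb{\mathsf b}\def\sm{\mathsf m}
\def\bw{\mathbf w}\def\en{\mathfrak e}\def\ua{u^{\rm app}}\def\ul{u^{\rm loc}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The Cauchy--Born Approximation through Shock Formation}
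\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Newtonian dynamics of a crystal in up to three dimensions while its Cauchy--Born approximation forms a shock, in a pressure wave or in a shear wave. We find the exact order of the error up to and including the shock time, and show that the atoms pass this time along a universal Painlev\'e profile.
\end{abstract}
\maketitle

\section{Introduction}
The Cauchy--Born rule replaces a crystal by a continuum whose stored energy at a given strain is that of the uniformly strained lattice. Newton's equations then become a quasilinear wave equation. For short times this approximation was justified by E and Ming \cite{EM}, by Blanc, Le Bris and Lions \cite{BLL} for chains, and by Ortner and Theil \cite{OT}. The last of these works gives an error of order $\eps^2$ for general many-body interactions, where $\eps$ is the lattice spacing, and asks for the maximal time interval on which such an estimate holds. Braun \cite{Br} proved it on every compact interval on which the continuum solution is smooth and atomistically stable.

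This leaves out the formation of a shock, at which the constants in all these results blow up. For chains, Blanc and Josien \cite{BJ} showed that the dynamics need not converge to the entropy solution once a shock is present. The main contribution of this article is to resolve the transition itself in two and three dimensions, for curved fronts and for any simple wave family.

In one dimension, Dubrovin conjectured that Hamiltonian systems, among them the Fermi--Pasta--Ulam chain, pass a gradient catastrophe along a special solution of the Painlev\'e equation $P_I^2$ \cite{Du1,Du2,DGKM}. This solution goes back to \cite{GP,Su}. Claeys and Grava \cite{CG} proved the conjecture for the Korteweg--de Vries equation, using integrability. A two-dimensional version was conjectured for Kadomtsev--Petviashvili equations in \cite{DGK}. The closest rigorous analysis without integrability that we can cite is that of the vanishing viscosity limit in one dimension \cite{ChG,ACG}. A crystal is neither integrable nor dissipative. It also carries waves of several speeds, and its short waves are not described by the continuum equation.

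\subsection{Main results}
Consider unit masses on a lattice $\eps\Lambda\subset\R^d$, $d\le3$, with displacements in $\R^n$ and potential energy
\[
\sum_{x\in\eps\Lambda}V\big((D_\rho u^\eps(x))_{\rho\in\cR}\big),\qquad D_\rho v(x)=\frac{v(x+\eps\rho)-v(x)}{\eps}.
\]
The Cauchy--Born energy density is $W(F)=V(F\cR)$, where $F\cR=(F\rho)_{\rho\in\cR}$. Let $u$ solve
\begin{equation}\label{CB}
u_{tt}=\dv DW(\nabla u),\qquad -t_0\le t<0,
\end{equation}
and form a nondegenerate shock at $(x,t)=(0,0)$, moving with speed $\lambda$ in the direction $e_1$. We write $x=(x_1,y)$. The precise assumptions are (H1)--(H3) in \S\ref{s:hyp}; they do not require small strains. At $t=-t_0$ the atoms have the data
\begin{equation}\label{data}
u^\eps=u+\eps^2w_0^\eps,\qquad u^\eps_t=u_t+\eps^2w_1^\eps,
\end{equation}
where $w_0^\eps,w_1^\eps:\R^d\to\R^n$ and each of their derivatives are bounded uniformly in $\eps$. Put
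\[
{\rm err}(t)=\sup_{x\in\eps\Lambda}\Big(|u^\eps_t-u_t|(x,t)+\max_{\rho\in\cR}\big|D_\rho u^\eps(x,t)-\nabla_\rho u(x+\tfrac\eps2\rho,t)\big|\Big).
\]

\begin{thmA}
Assume {\rm(H1)--(H3)} and fix $K\ge1$. For small $\eps$, Newton's equations with the data \eqref{data} have a solution on $[-t_0,K\eps^{4/7}]$, and
\[
{\rm err}(t)\le \frac{C\eps^2}{(|t|+\eps^{4/7})^3}\qquad\text{for }-t_0\le t\le0.
\]
There are $c,t_1>0$, independent of $\eps$, such that the reverse inequality holds, with $c$ in place of $C$, for $-t_1\le t\le0$.
\end{thmA}

Thus the uniform $O(\eps^2)$ estimate holds exactly on the compact subintervals of $[-t_0,0)$. At the shock time the approximation still converges, with exact order $\eps^{2/7}$.

Near the origin, the singularity of $u$ is that of the real root $z$ of
\begin{equation}\label{cubic}
f(z):=X-Tz+\tfrac16z^3=0,
\end{equation}
where $X,T$ are smooth functions of $(x,t)$. To leading order, $X$ is proportional to the distance from the front and $T=\kappa t-\pi(y)$, with $\kappa>0$ and a positive definite quadratic form $\pi$. We have $(u_t,\nabla u)=(a_t,\nabla a)+z\,\bb\otimes(-\lambda,e_1)$ up to higher order, with $a$ smooth and $\bb\in\R^n$ (Lemma \ref{l:nf}). The crystal replaces $z$ by the real pole-free solution $U(X,T)$ of
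\begin{equation}\label{PI2}
X-TU+\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}=0
\end{equation}
constructed in \cite{CV}.

\begin{thmB}
In the setting of Theorem A, let $h$ be the constant multiple of $\eps$ given by \eqref{const}, and let
\[
Z=h^{2/7}\,U\big(h^{-6/7}X,\ h^{-4/7}T\big).
\]
For $|t|\le K\eps^{4/7}$, $|y|\le K\eps^{2/7}$ and $|X|\le K\eps^{6/7}$,
\begin{align*}
u_t^\eps(x,t)&=a_t-\lambda Z\,\bb+O(\eps^{4/7})&&\text{at atoms }x,\\
D_\rho u^\eps(x-\tfrac\eps2\rho,t)&=\nabla_\rho a+\rho_1Z\,\bb+O(\eps^{4/7})&&\text{at bond midpoints }x.
\end{align*}
\end{thmB}

Apart from $W$, the profile involves a single property of the crystal: the first dispersive correction $\beta$ of the phonon branch that breaks. Its sign fixes the orientation of $X$, and so the side of the front on which $U$ develops its oscillations \cite{GP,Cl}. For $d=1$ the formula is that of \cite{Du2} for strain and velocity.

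\subsection{New concepts}
The energy estimate for the lattice loses a factor $|t|^{-C}$. The exponent $C$ depends on the short phonons and may be large. Three devices overcome this.

First, we insert $Z$ and two explicit primitives into a normal form of $u$. This follows Ludwig's treatment of caustics \cite{Lu}, and gives one approximate solution on both sides of the shock time, with no matching.

Second, we prove an estimate for the linearised continuum equation whose growth exponent does not depend on $W$ (Proposition \ref{p:lin}). This is the central step. Near the singularity, the equation controls normal derivatives of all other wave families by tangential derivatives. Those families therefore carry little energy in the thin layer where amplification occurs. The argument costs one derivative, which we recover by weakening the weights at high orders, in the spirit of Christodoulou's descent scheme \cite{Ch}. It needs no ordering of the wave speeds. The norms are local on the scale $|t|$, which keeps the Sobolev embedding sharp for $d=3$.

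Third, iterating this estimate reduces the residual by any power of $\eps^2|t|^{-7/2}$. A high enough power beats the loss $|t|^{-C}$, much as in Grenier's method \cite{Gr}.

\subsection{Outline}
Section \ref{s:at} introduces the atomistic model and Section \ref{s:cb} the continuum singularity. Section \ref{s:cons} constructs the approximate solution. Section \ref{s:lin} treats the linearised equation, and Section \ref{s:conv} proves the main results. The appendices contain estimates for $U$ and examples that satisfy our hypotheses.

\subsection{Summary of notation}
We write $\pp v=(v_t,\nabla v)$ and $\nabla_\rho=\rho\cdot\nabla$. The \emph{tangential} derivatives are $\pp_t+\lambda\pp_1,\pp_2,\dots,\pp_d$, and $\pp'$ denotes any of them. For $\gamma=(\gamma_1,\gamma')$, the operator $\pp^\gamma$ consists of $\gamma_1$ factors $\pp_1$ and $|\gamma'|$ tangential factors. It is \emph{spatial} if $\pp_t+\lambda\pp_1$ does not occur. We set
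\[
[\gamma]=\tfrac32\gamma_1+|\gamma'|,\qquad \tau=\max\{-t,\eps^{4/7}\}.
\]
Throughout, $-t_0\le t\le K\eps^{4/7}$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ are independent of $\eps$, $x$ and $t$. They may depend on $V$, $u$, $K$, the bounds in \eqref{data}, and the number of derivatives.

\section{The Atomistic Model}\label{s:at}
\subsection{Assumptions on the interaction potential}
Let $\Lambda$ be a Bravais lattice, generated by a finite set $\cR=-\cR\subset\Lambda\setminus\{0\}$. The site energy $V$ is smooth on an open subset of $(\R^n)^\cR$ and has the inversion symmetry
\begin{equation}\label{inv}
V\big((-g_{-\rho})_{\rho\in\cR}\big)=V(g).
\end{equation}
Its partial derivatives are $V_\rho$ and $V_{\rho\varsigma}$. Let $D^s$ be the stencil $D$ with spacing $s$ in place of $\eps$. The force and the residual are
\[
\cA_s(v)=-\sum_\rho D^s_{-\rho}V_\rho(D^sv),\qquad \cN_s(v)=v_{tt}-\cA_s(v).
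\]
Newton's equations read $\cN_\eps(u^\eps)=0$. They make sense on all of $\R^d$, where they decouple into the translates of $\eps\Lambda$. We solve them on $\R^d$ and restrict to $\eps\Lambda$ at the end.

The dynamical matrix
\[
\sH(F,k)=\sum_{\rho,\varsigma}V_{\rho\varsigma}(F\cR)(e^{-ik\cdot\rho}-1)(e^{ik\cdot\varsigma}-1)
\]
is real, symmetric and even in $k$, by \eqref{inv}.

\subsection{Expansion of the force}
\begin{lemma}\label{l:exp}
$\cA_s(v)$ extends to a smooth even function of $s$, with $\cA_0(v)=\dv DW(\nabla v)$. The derivative $\pp_s^m\cA_s(v)(x)$ is a finite sum of averages, with bounded coefficients, of terms
\[
D^{j+1}V(D^sv)\big[\nabla^{k_1+1}v,\dots,\nabla^{k_j+1}v\big],\qquad k_i\ge1,\quad k_1+\dots+k_j=m+1,
\]
whose factors are evaluated within $O(|s|)$ of $x$. The terms with $j=1$ in $\frac12\pp_s^2\cA_s(v)|_{s=0}$ form the fourth-order part of the operator with symbol $-\sH(F,k)$, where $F=\nabla v(x)$.
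\end{lemma}
\begin{proof}
We have $D_\rho^sv(x)=\int_0^1\nabla_\rho v(x+\theta s\rho)\,d\theta$, and so
\[
\cA_s(v)(x)=\sum_{\rho,\varsigma}\int_0^1\!\!\int_0^1V_{\rho\varsigma}\big(D^sv(x-\theta s\rho)\big)\,\nabla_\rho\nabla_\varsigma v(x-\theta s\rho+\theta's\varsigma)\,d\theta'd\theta.
\]
Differentiate in $s$. The terms with $j=1$ are those in which $V_{\rho\varsigma}$ is not differentiated. Evenness follows from $D^{-s}_\rho=-D^s_{-\rho}$ and \eqref{inv}.
\end{proof}

\subsection{Stability}
We call $F$ \emph{stable} if $\sH(F,k)\ge c\sum_\rho|e^{ik\cdot\rho}-1|^2$ for all $k$ and some $c>0$. The following is a version of Braun's G\aa rding inequality \cite{Br}.

\begin{lemma}\label{l:gar}
Let $F(x)$ be uniformly continuous, with values in a compact set $\cK$ of stable matrices. There are $c,\delta,M>0$, depending only on $V$, $\cK$ and the modulus of continuity, such that $|H(x)-D^2V(F(x)\cR)|\le\delta$ implies
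\[
\int H[Dw,Dw]+M|w|^2\,dx\ge c\int|Dw|^2\,dx\qquad\text{for all }w\in L^2 .
\]
\end{lemma}
\begin{proof}
If $F$ is constant, use Plancherel's theorem. In general take a partition $\sum\zeta_i^2=1$ on a small fixed scale, write $\zeta_iD_\rho w=D_\rho(\zeta_iw)-(D_\rho\zeta_i)\,w(\cdot+\eps\rho)$, and freeze $F$ on each piece.
\end{proof}

\section{The Cauchy--Born Shock}\label{s:cb}
\subsection{Assumptions}\label{s:hyp}
A \emph{null Lagrangian} is a symmetric quadratic form $\sN$ on $\R^{n\times d}$ with $\sN_{ia,jb}=-\sN_{ib,ja}$.

\smallskip\noindent\textbf{(H1) Stability.} $\pp u$ is bounded. Every $F$ in the closure $\cK$ of the range of $\nabla u$ is stable, with $F\cR$ in the domain of $V$, and $D^2W(F)$ is positive definite after addition of a suitable null Lagrangian.

\smallskip\noindent\textbf{(H2) Nondegenerate shock.} Outside each neighbourhood of the origin, $u$ is smooth up to $t=0$ and all derivatives of $\pp u$ are bounded. Near the origin there are smooth functions $\varphi,\hat u,\hat g$ of $(\alpha,y,t)$ such that
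\[
u(\varphi,y,t)=\hat u,\qquad \pp_1u(\varphi,y,t)=\hat g\qquad\text{for }t<0,
\]
and such that, at the origin,
\[
\varphi=\varphi_\alpha=0,\quad\nabla_y\varphi=0,\quad\nabla_{\alpha,y}\varphi_\alpha=0,\quad\nabla^2_{\alpha,y}\varphi_\alpha>0,\quad\varphi_{\alpha t}<0,\quad\hat g_\alpha\ne0.
\]

Put $F_*=\nabla u(0,0)$, $\lambda=\varphi_t(0)$, and $\sH(F_*,se_1)=s^2\sA-s^4\sB+O(s^6)$. Then $\sA$ is the acoustic tensor of $W$ in the direction $e_1$. We shall see that $\sA\hat g_\alpha(0)=\lambda^2\hat g_\alpha(0)$.

\smallskip\noindent\textbf{(H3) Simple dispersive branch.} $\lambda>0$, the eigenvalue $\lambda^2$ of $\sA$ is simple, and $\beta:=\hat g_\alpha(0)\cdot\sB\hat g_\alpha(0)/|\hat g_\alpha(0)|^2\ne0$.

\smallskip
The last condition in (H1) follows from stability if $\min\{d,n\}\le2$ \cite{Te}. For $n=d=3$ it holds near any $F$ with $D^2W(F)[G,G]\ge c|{\rm sym}\,G|^2$, because $({\rm tr}\,G)^2-{\rm tr}\,G^2$ is a null Lagrangian. Condition (H2) is Alinhac's geometric blow-up of cusp type \cite{Al1,Al2}. In (H3), the squared frequency of the breaking branch is $\lambda^2s^2-\beta s^4+O(s^6)$. Appendix \ref{a:ex} constructs solutions satisfying (H1)--(H3).

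With $\mu=\varphi_{\alpha\alpha\alpha}(0)>0$, define
\begin{equation}\label{const}
\kappa=-\frac{\varphi_{\alpha t}(0)}\mu,\qquad\nu=\frac{\sgn\beta}\mu,\qquad\bb=-(\sgn\beta)\,\hat g_\alpha(0),\qquad h=\Big(\frac{6\beta\nu^3}{\lambda\kappa}\Big)^{1/2}\eps.
\end{equation}

\subsection{Normal form}
\begin{lemma}\label{l:nf}
On a neighbourhood $\cO$ of the origin there are smooth functions $X,T,a,b,b'$ of $(x,t)$, and a smooth function $m(\xi,x,t)$, with the following properties. For $t\le0$, \eqref{cubic} has a unique real root $z$, and
\begin{equation}\label{nf}
u=a+bP_0+b'Q_0+r(z),
\end{equation}
where
\[
P_0=\int_0^zf(\xi)\,d\xi,\qquad Q_0=\int_0^z\xi f(\xi)\,d\xi,\qquad r(z)=\int_0^z\xi^2m\,f(\xi)\,d\xi.
\]
Moreover $X(0)=0$, $\pp X(0)=\nu(-\lambda,e_1)$, $\nu b(0)=\bb$, and
\begin{equation}\label{T}
T=\kappa t-\pi(y)+O(|X|+|y|^3+|t|^{3/2})
\end{equation}
with $\pi$ positive definite. For $t\le0$ and $\ell_0^2:=|t|+\alpha^2+|y|^2$,
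\begin{equation}\label{J}
J:=\tfrac12z^2-T\approx\ell_0^2\approx|X|^{2/3}+|T|,\qquad z=-(\sgn\beta)(\alpha+l\cdot y)+O(\ell_0^2),
\end{equation}
where $l$ is a constant vector.
\end{lemma}
\begin{proof}
Let $\Psi(\alpha,x,t)=x_1-\varphi(\alpha,y,t)$, so that $\Psi(\alpha,0,0)=-\mu\alpha^3/6+O(\alpha^4)$. By the Malgrange preparation theorem, $\Psi$ is a nonvanishing smooth function times a monic cubic in $\alpha$ with smooth coefficients. Completing the cube gives
\[
\Psi=E(\alpha,x,t)\,f(z),\qquad z=-(\sgn\beta)(\alpha+\alpha_0(x,t)),\qquad E(0)=1/\nu,
\]
where $X,T,\alpha_0$ vanish at the origin. Differentiation there gives $\pp X(0)$.

Let $t\le0$ and $\Psi=0$. By (H2), $\varphi_\alpha\approx\ell_0^2$ and $x_1=O(\ell_0^2)$. Hence the root is unique and has the stated expansion. Differentiating $\Psi=Ef$ in $\alpha$ gives $J=\varphi_\alpha(\mu^{-1}+O(\ell_0))$. Therefore $T=O(\ell_0^2)$ and $X=O(\ell_0^3)$. Since also $J\lesssim|X|^{2/3}+|T|$, we have \eqref{J}. At $\alpha=-l\cdot y$ we get $T=-J+O(\ell_0^4)=\kappa t-\pi(y)+O(\ell_0^3)$, where $\pi(y)$ is $\nabla^2_{\alpha,y}\varphi_\alpha(0)/(2\mu)$ evaluated on $(-l\cdot y,y)$. This identifies the Taylor coefficients of $T$ in the smooth coordinates $(X,y,t)$, and proves \eqref{T} for both signs of $t$.

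Finally, let
\[
\tilde u(\alpha,x,t)=\hat u(0,y,t)+\hat g(0,y,t)\Psi(0,x,t)+\int_0^\alpha\hat g_\alpha\Psi\,d\alpha'.
\]
For $t\le0$ we have $\hat u_\alpha=\hat g\varphi_\alpha$, so integration by parts shows that $\tilde u=u$ where $\Psi=0$. As a function of $(z,x,t)$, it satisfies $\pp_z\tilde u=-(\sgn\beta)\hat g_\alpha Ef$. Expand the factor in front of $f$ as $b+b'z+z^2m$, and let $a=\tilde u|_{z=0}$.
\end{proof}

\section{Consistency}\label{s:cons}
\subsection{The profile}
We use the following facts from \cite{CV}; see also \cite{CG}. There is a real solution $U$ of \eqref{PI2} that is smooth on $\R^2$ and satisfies
\begin{equation}\label{KdV}
U_T+UU_X+\tfrac1{12}U_{XXX}=0.
\end{equation}
Everything else we need is in the next proposition, proved in Appendix \ref{a:P}.

\begin{proposition}\label{p:P}
Let $L=|X|^{1/3}+|T|^{1/2}$. There are $c_0,L_0>0$ such that on $\Omega=\{T\le c_0|X|^{2/3},\ L\ge L_0\}$ the real root $z$ is unique, $J\approx L^2$, and
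\[
|\pp_X^j\pp_T^k(U-z)|\lesssim L^{-6-3j-2k},\qquad U-z=-\frac{z_X^2+2zz_{XX}}{24J}+O(L^{-13}).
\]
\end{proposition}

Write $U_j=\pp_X^jU$ and $\Theta=\frac12U^2+\frac1{12}U_2$, and define
\begin{align*}
\mathsf P&=XU-\tfrac12TU^2+\tfrac1{24}(U^4+UU_1^2)+\tfrac1{240}(U_1U_3-\tfrac12U_2^2),\\
\mathsf Q&=X\Theta-T\big(\tfrac13U^3+\tfrac1{12}UU_2-\tfrac1{24}U_1^2\big)+\tfrac1{30}U^5+\tfrac1{72}U^3U_2+\tfrac1{48}U^2U_1^2\\
&\quad+\tfrac1{240}UU_1U_3+\tfrac1{720}UU_2^2-\tfrac1{1440}U_1^2U_2+\tfrac1{5760}U_3^2.
\end{align*}
Then $\mathsf P_X-U$ and $\mathsf Q_X-\Theta$ are the left side of \eqref{PI2} multiplied by $U_X$ and by $\Theta_X$, so both vanish. Let $P=h^{8/7}\mathsf P$ and $Q=h^{10/7}\mathsf Q$, evaluated at $(h^{-6/7}X,h^{-4/7}T)$. Then
\begin{equation}\label{PQ}
P_X=Z,\qquad Q_{XX}=-Z_T,\qquad Z_T+ZZ_X=-\tfrac1{12}h^2Z_{XXX}.
\end{equation}
Setting $h=0$ and $Z=z$ in the polynomial expressions for $P,Q$ gives $P_0,Q_0$.

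\subsection{Symbols}
In $\cO$ put $\ell=\eps^{2/7}+|X|^{1/3}+|T|^{1/2}$, and outside $\cO$ put $\ell=1$. After shrinking $\cO$, \eqref{T} gives, for $t\le K\eps^{4/7}$,
\[
\ell\approx\eps^{2/7}+|X|^{1/3}+|t|^{1/2}+|y|,\qquad|x_1|\lesssim\ell^2,\qquad T\le\tfrac12c_0|X|^{2/3}+O(\eps^{4/7}).
\]
So there is $K'$ such that $(h^{-6/7}X,h^{-4/7}T)\in\Omega$ in the \emph{outer zone} $\{\ell\ge K'\eps^{2/7}\}\cap\cO$. There $z$ is defined also for $t>0$. In the rest of $\cO$ the rescaled point stays in a compact set. Translations by $O(\eps)$ change $\ell$ by a bounded factor.

A family $g^\eps$ belongs to $S^m$ if $|\pp^\gamma g^\eps|\lesssim\ell^{m-2[\gamma]}$ in $\cO$ for all $\gamma$. A pair $(g^\eps,g^0)$ belongs to $\cS^m$ if $g^\eps\in S^m$ and the $\eps$-independent \emph{partner} $g^0$ satisfies
\[
|\pp^\gamma(g^\eps-g^0)|\lesssim\eps^2\ell^{m-7-2[\gamma]}\qquad\text{in the outer zone.}
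\]
Operations act on both members of a pair. The product and chain rules give the following.
\begin{itemize}
\item Orders add under products. The derivatives $\pp_1,\pp_t$ lower the order by $3$, and $\pp'$ lowers it by $2$. A smooth function of $(x,t)$ and of elements of $\cS^1$ lies in $\cS^0$.
\item A smooth function of $(x,t)$ is its own partner. It lies in $\cS^1$ if it vanishes at the origin, and in $\cS^2$ if its $y$-gradient also vanishes there. We have $T\in\cS^2$ and $X\in\cS^3$.
\item If $g\in S^m$, then $(\eps^2g,0)\in\cS^{m+7}$, because $\eps^2\le\ell^7$.
\item By Proposition \ref{p:P}, $\pp_X^j\pp_T^k(Z,z)\in\cS^{1-3j-2k}$. The same follows for $(P,P_0)$ and $(Q,Q_0)$, with $4$ and $5$ in place of $1$. Also $(r(Z),r(z))\in\cS^6$.
\end{itemize}

\subsection{The approximate solution}
\begin{proposition}\label{p:app}
There is a smooth function $\ua$ on $\R^d\times[-t_0,K\eps^{4/7}]$ such that
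\begin{align}
|\pp^\gamma\cN_\eps(\ua)|&\lesssim\eps^2\ell^{-7-2[\gamma]},\label{res}\\
|\pp^\gamma\pp\ua|&\lesssim\ell^{1-2[\gamma]}&&(\gamma\ne0),\label{reg}\\
|\pp^\gamma\pp(\ua-u)|&\lesssim\eps^2\ell^{-6-2[\gamma]}&&(t\le-\eps^{4/7},\text{ or }t\le0\text{ and }\gamma=0).\label{close}
\end{align}
Near the origin, with a partner given by $u$ for $t\le0$,
\begin{equation}\label{lead}
\pp\ua-\pp a-Z\,\bb\otimes(-\lambda,e_1)\in\cS^2.
\end{equation}
At $t=-t_0$, $\ua-u=O(\eps^2)$ with all derivatives. As $\eps\to0$, $\nabla\ua(x,t)-\nabla u(x,\min\{t,0\})\to0$ uniformly. Finally, with $\C'=D^3W(F_*)[\bb\otimes e_1]$,
\begin{equation}\label{gnl}
\sA\bb=\lambda^2\bb,\qquad\nu\,\C'[\bb\otimes e_1,\bb\otimes e_1]=2\lambda\kappa|\bb|^2.
\end{equation}
\end{proposition}
\begin{proof}
\emph{1. Local ansatz.} For a vector $b''$ to be chosen, let
\[
\ul=a+bP+b'Q+r(Z)+h^2b''Z_X.
\]
Its partner $u^0$ is the right side of \eqref{nf}. The rules above give \eqref{lead} for $\ul$. Let the indices $i,j$ denote derivatives in $t,x_1,\dots,x_d$. By \eqref{PQ}, modulo $\cS^0$,
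\[
\pp_i\pp_j\ul=X_iX_j\big(bZ_X-b'Z_T+h^2b''Z_{XXX}\big)+(X_iT_j+X_jT_i)\,bZ_T.
\]
Here $Z_X$ has order $-2$, while $Z_T$ and $h^2Z_{XXX}$ have order $-1$. The coefficients of the terms of order $-1$ may be frozen at the origin.

\emph{2. The residual.} Expand $\cA_\eps$ to fourth order in $\eps$ by Lemma \ref{l:exp}. A term of $\pp_s^m\cA_s(\ul)$ with $j$ factors lies in $S^{j-3(m+1)}$. Hence the remainder, and the terms with $m=2$ and $j\ge2$, contribute to $\cS^0$. If $m=2$ and $j=1$, we gain one order from each tangential derivative, and one from replacing $\nabla\ul$ by $F_*$. Thus
\[
\cN_\eps(\ul)=\cN_0(\ul)-\eps^2\nu^3\sB\bb\,Z_{XXX}\quad\text{mod }\cS^0.
\]
Also $D^2W(\nabla\ul)=D^2W(\nabla a)+Z\C'$ modulo $\cS^2$. Put $\sM=\nu^2(\lambda^2-\sA)$. Then, modulo $\cS^0$,
\begin{equation}\label{main}
\cN_\eps(\ul)=\sm_0Z_X+\sm_1Z_T-\sm_2ZZ_X+(h^2\sM b''-\eps^2\nu^3\sB\bb)Z_{XXX}.
\end{equation}
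Here $\sm_0$ is a smooth function of $(x,t)$ with $\sm_0(0)=\nu(\lambda^2-\sA)\bb$. The constant vectors $\sm_1,\sm_2$ are given by
\[
\sm_1=-2\big(\lambda T_t(0)+T_{x_1}(0)\sA\big)\bb-\sM b'(0),\qquad \sm_2\cdot p=\nu\,\C'[\bb\otimes e_1,p\otimes e_1].
\]

\emph{3. Cancellation.} For $t<0$ the partner of the left side of \eqref{main} is $\cN_0(u)=0$. Since $z_X=-1/J$ and $z_T=-zz_X$, letting $\eps\to0$ gives
\[
\sm_0-(\sm_1+\sm_2)z=O(\ell_0^2).
\]
The variables $\alpha$ and $y$ are independent, so \eqref{J} forces $\sm_0(0)=0$, $\nabla_y\sm_0(0)=0$ and $\sm_1=-\sm_2$. In particular $\sA\bb=\lambda^2\bb$ and $\sm_0Z_X\in\cS^0$. Since $(T_t+\lambda T_{x_1})(0)=\kappa$, the identity $\bb\cdot\sm_2=-\bb\cdot\sm_1$ is the rest of \eqref{gnl}.

By \eqref{PQ}, what remains of \eqref{main} is
\[
\big(h^2\sM b''+\tfrac1{12}h^2\sm_2-\eps^2\nu^3\sB\bb\big)Z_{XXX}.
\]
By \eqref{const} and \eqref{gnl}, the vector $\frac1{12}h^2\sm_2-\eps^2\nu^3\sB\bb$ is orthogonal to $\bb$. By (H3), $\bb$ spans the kernel of the symmetric matrix $\sM$. So we can choose $b''$, independently of $\eps$, to make the bracket vanish. Then $(\cN_\eps(\ul),\cN_0(u^0))\in\cS^0$.

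\emph{4. Positive times and gluing.} Because $f(z)=0$, the derivatives of $z$ drop out of $\pp u^0$, which is therefore a smooth function of $(\alpha,y,t)$. Hence $\varphi_\alpha\cN_0(u^0)$ is smooth in $(\alpha,y,t)$, and it vanishes for $t\le0$. In the outer zone $|\varphi_\alpha|\approx J\gtrsim\eps^{4/7}$, and $t\le K\eps^{4/7}$. So $\cN_0(u^0)$ and its derivatives are $O(\eps^N)$ for every $N$. This proves \eqref{res} in the outer zone. In the rest of $\cO$, \eqref{res} is the $S^0$ bound, since there $\eps^2\ell^{-7}\approx1$.

Extend $u$ smoothly past $t=0$ away from the origin. The residual $\cN_0$ of the extension vanishes to infinite order at $t=0$. Put $\ua=\zeta\ul+(1-\zeta)u$, with a fixed cut-off $\zeta$ supported in $\cO$ and equal to $1$ near the origin. Where $0<\zeta<1$ we have $\ul-u=O(\eps^2)$ with all derivatives. With Lemma \ref{l:exp}, this gives \eqref{res} everywhere.

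The bounds \eqref{reg} and \eqref{close} follow from \eqref{lead}. Outside the outer zone we use that $u$ obeys the partner's bounds with $\ell_0$ in place of $\ell$, and that $\ell_0\approx\ell$ for $t\le-\eps^{4/7}$. The uniform convergence holds because $\nabla\ua=F_*+O(\ell)$, and $\nabla\ua$ is uniformly Lipschitz away from the origin.
\end{proof}

\section{The Linearised Wave Equation}\label{s:lin}
\subsection{Local norms}
Let $\vartheta=(2d+1)/4\le7/4$. At each time $t$ define
\[
\|g\|_k=\tau^{-\vartheta}\sup_{x_0}\sum_{|\gamma|\le k}\tau^{[\gamma]}\|\pp^\gamma g(\cdot,t)\|_{L^2(B(x_0,\tau))}.
\]
Let $|g|_k$ be the same norm with spatial $\gamma$ only. Both are translation invariant. A box with one side $\tau^{3/2}$ and $d-1$ sides $\tau$ has volume $\tau^{2\vartheta}$. Sobolev's inequality on such boxes gives, for both norms,
\begin{equation}\label{sob}
\tau^{[\gamma]}\sup_x|\pp^\gamma g|\lesssim\|g\|_{|\gamma|+2},\qquad\|\nabla g\|_k\lesssim\tau^{-3/2}\|g\|_{k+1},\qquad\|Dg\|_k\lesssim\|\nabla g\|_k.
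\end{equation}
Sobolev's inequality in $y$ alone gives
\begin{equation}\label{soby}
\|g(\cdot,t)\|_{L^2(B(x_0,R))}\lesssim R^{(d-1)/2}\tau^{3/4}\|g\|_2\qquad(R\le\tau).
\end{equation}
Since $\ell\gtrsim\tau^{1/2}+|X|^{1/3}$ in $\cO$, integration of \eqref{res} gives
\begin{equation}\label{res2}
\|\cN_\eps(\ua)\|_k\lesssim\eps^2\tau^{-7/2}.
\end{equation}
For $0<\delta\le1$ we use the weight
\[
\chi=\big(1+\delta^2|x-x_0|^2/\tau^2\big)^{-d}.
\]
It satisfies $|\nabla\chi|\le d\delta\chi/\tau$ and $-2d\chi/\tau\le\chi_t\le0$. For fixed $\delta$, $\sup_{x_0}\int\chi|g|^2$ is equivalent to $\sup_{x_0}\|g\|^2_{L^2(B(x_0,\tau))}$.

\subsection{The growth estimate}
Let $\C=D^2W(\nabla u)$ and $\cL v=v_{tt}-\dv(\C\nabla v)$. In this subsection $t\le-\eps^{4/7}$, so that $\tau=|t|$. By Proposition \ref{p:app}, $|\pp^\gamma\C|\lesssim\ell^{1-2[\gamma]}$ for $\gamma\ne0$. Near the origin,
\begin{equation}\label{dC}
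\pp_1\C=-\nu J^{-1}\C'+O(\tau^{-1/2}),\qquad\C_t=\lambda\nu J^{-1}\C'+O(\tau^{-1/2}).
\end{equation}
We also have
\begin{equation}\label{kJ}
\kappa/J\le\tau^{-1}+O(\tau^{-1/2}).
\end{equation}
Indeed, if $J<\kappa\tau$ then $\ell_0^2\approx\tau$, and \eqref{T} gives $J\ge-T\ge\kappa\tau-O(\tau^{3/2})$.

By (H1) and a partition of unity, there is a smooth field $\sN(x,t)$ of null Lagrangians, with bounded derivatives, such that $\tilde\C=\C+\sN$ is uniformly positive definite. The operator $\dv(\sN\nabla\,\cdot)$ has order one. Thus $\cL v=g$ is a symmetric hyperbolic system for $\pp v$, and is solvable for data and sources whose derivatives are all bounded.

\begin{proposition}\label{p:lin}
For every $k$ there is $k'$ such that solutions of $\cL v=g$ satisfy
\[
\tau^{19/8}\|\pp v(t)\|_k\lesssim\|\pp v(-t_0)\|_{k'}+\int_{-t_0}^t|t'|^{19/8}\|g(t')\|_{k'}\,dt'.
\]
\end{proposition}
What matters below is that $19/8<5/2$.

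\begin{proof}
\emph{1. Energies.} For $\bw=\pp w=(p,G)$ let $\en(\bw)=\frac12|p|^2+\frac12\tilde\C[G,G]$. Then
\begin{equation}\label{en}
\pp_t\en-\dv(p\cdot\tilde\C G)=p\cdot\cL w+\tfrac12\C_t[G,G]+O(\en).
\end{equation}
Choose $C_0$, independent of $k$, with $\frac12\C_t[G,G]\le C_0\tau^{-1}\en$. Put $\sigma_j=(j-k)_+/12$, and fix $k'>k$ with $2\sigma_{k'}\ge C_0$. For small $\eta,\delta>0$ and $|\gamma|\le k'$, set
\begin{gather*}
w_\gamma=\pp^\gamma v,\qquad\bw_\gamma=\pp w_\gamma,\qquad\omega_\gamma=\eta^{\gamma_1+2|\gamma'|}\tau^{[\gamma]+\sigma_{|\gamma|}},\\
Y^2=\sum_\gamma\omega_\gamma^2\,\en(\bw_\gamma),\qquad\cE=\int\chi Y^2dx.
\end{gather*}
In this proof $C$ denotes constants independent of $\eta$ and $\delta$, while $\lesssim$ may depend on them.

\emph{2. Commutators.} Let $\C_{11}$ be the coefficient of $\pp_1^2$ in $\dv(\C\nabla\,\cdot)$. We claim that
\begin{equation}\label{comm}
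\cL w_\gamma=\pp^\gamma g+\gamma_1(\pp_1\C_{11})\pp_1w_\gamma+r_\gamma,\qquad\omega_\gamma|r_\gamma|\le\big(C\eta\tau^{-1}+O(\tau^{-1/2})\big)Y.
\end{equation}
The commutator consists of terms $(\pp^\iota\nabla\C)\,\nabla w_{\gamma-\iota}$ and $(\pp^\iota\C)\,\nabla\pp_jw_{\gamma-\iota}$, with $0\ne\iota\le\gamma$. Recall that $\tau^{[\iota]}|\pp^\iota\C|\le C\tau^{1/2}$ and that $\sigma_j$ is nondecreasing. After multiplication by $\omega_\gamma$, a term of the first kind is at most $C\eta\tau^{-1}Y$. A term of the second kind is $O(\tau^{-1/2})Y$ if $j\ge2$. If $j=1$, it is at most $C\eta^{\iota_1+2|\iota'|-1}\tau^{-1}Y$. This is admissible unless $\pp^\iota=\pp_1$. In that case a tangential component of $\nabla$ again gives $O(\tau^{-1/2})Y$, and the normal component is the term displayed in \eqref{comm}.

\emph{3. Growth of the breaking wave.} By \eqref{dC}, the two terms of size $\tau^{-1}$ in \eqref{en} and \eqref{comm} add up, near the origin, to $J^{-1}q_\gamma(\bw_\gamma)+O(\tau^{-1/2})\en(\bw_\gamma)$, where
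\[
q_\gamma(p,G)=\tfrac12\nu\lambda\,\C'[G,G]-\gamma_1\nu\,\C'[p\otimes e_1,\,Ge_1\otimes e_1].
\]
Let a star denote values at the origin, and define
\[
\cB(p,G)=\big(\lambda p+(\tilde\C_*G)e_1,\ \lambda G+p\otimes e_1\big).
\]
If $\cB(p,G)=0$, then $G=-p\otimes e_1/\lambda$ and $\sA p=\lambda^2p$. By (H3), the kernel of $\cB$ is spanned by $(-\lambda\bb,\bb\otimes e_1)$. On this vector $\en_*=\lambda^2|\bb|^2$, and \eqref{gnl} gives $q_\gamma=\kappa(1+2\gamma_1)\en_*$. Hence there is $M_\delta$ such that
\[
q_\gamma(\bw)\le\kappa(1+2\gamma_1+\delta)\,\en_*(\bw)+M_\delta|\cB\bw|^2\qquad\text{for all }\bw.
\]
Using \eqref{kJ} and $\en_*=(1+O(\ell))\en$, we obtain
\begin{equation}\label{grow}
J^{-1}q_\gamma(\bw_\gamma)\le\Big(\frac{1+2\gamma_1+\delta}\tau+O(\tau^{-1/2})\Big)\en(\bw_\gamma)+M_\delta J^{-1}|\cB\bw_\gamma|^2.
\end{equation}
We need \eqref{grow} only for small $\tau$, and only in the layer $\Sigma=\{|X|\le\tau,\ |y|\le\tau^{1/3}\}$. Elsewhere $|\pp\C|\lesssim\tau^{-2/3}$.

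\emph{4. The other waves.} The components $(p,G)$ of $\bw_\gamma$ satisfy $G_t=\nabla p$ and $p_t=\dv(\tilde\C G)+\cL w_\gamma+O(|G|)$. Write $\pp_t=(\pp_t+\lambda\pp_1)-\lambda\pp_1$ and collect the normal derivatives:
\[
|\cB\pp_1\bw_\gamma|\lesssim\sum|\pp'\bw_\gamma|+\ell\,|\pp_1\bw_\gamma|+\tau^{-1}|\bw_\gamma|+|\cL w_\gamma|.
\]
In $\Sigma$ we have $\ell\lesssim\tau^{1/3}$. Since $\frac13-\frac32-\frac1{12}=-\frac54$, \eqref{comm} gives
\begin{equation}\label{ell}
\omega_\gamma|\cB\pp_1\bw_\gamma|\lesssim\tau^{-5/4}Y+\omega_\gamma|\pp^\gamma g|\qquad\text{in }\Sigma,\text{ for }|\gamma|<k'.
\end{equation}
For fixed $y$, the section of $\Sigma$ is an interval $I$ of length $\approx\tau$. On it $\chi$ varies by a bounded factor, $\int_IJ^{-1}dx_1\lesssim\tau^{1/3}$, and
\[
\sup_I|\cB\bw_\gamma|^2\lesssim\int_I\big(\tau^{-1}|\bw_\gamma|^2+|\bw_\gamma|\,|\cB\pp_1\bw_\gamma|\big)dx_1.
\]
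Therefore, for $|\gamma|<k'$,
\begin{equation}\label{other}
\int_\Sigma\chi J^{-1}\omega_\gamma^2|\cB\bw_\gamma|^2dx\lesssim\tau^{-11/12}\cE+\tau^\vartheta\|g\|_{k'}\,\cE^{1/2}.
\end{equation}
Now let $|\gamma|=k'$ and $\gamma_1\ge1$. Apply \eqref{ell} to the index with one factor $\pp_1$ removed. This gives $\omega_\gamma|\cB\bw_\gamma|\lesssim\tau^{1/4}Y+\tau^{3/2}\sum_\iota\omega_\iota|\pp^\iota g|$. Multiplying by $J^{-1}\omega_\gamma|\bw_\gamma|\lesssim\tau^{-1}Y$, we see that \eqref{other} holds for these $\gamma$ too.

\emph{5. Gronwall's inequality.} Multiply \eqref{en} by $\chi\omega_\gamma^2$, integrate and sum. The weight $\chi$ contributes at most $C\delta\tau^{-1}\cE$. Differentiating $\omega_\gamma^2$ gives the factor $-2([\gamma]+\sigma_{|\gamma|})/\tau$. This absorbs the term $2\gamma_1/\tau$ in \eqref{grow}. For the indices not covered by Step 4, namely $|\gamma|=k'$ and $\gamma_1=0$, it absorbs the whole growth $C_0/\tau$. Hence
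\[
\cE'\le\Big(\frac{1+C\delta+C\eta}\tau+O(\tau^{-11/12})\Big)\cE+O\big(\tau^\vartheta\|g\|_{k'}\big)\cE^{1/2}.
\]
Choose $\delta,\eta$ with $C\delta+C\eta\le\frac14$. Since $\tau^{-11/12}$ is integrable,
\[
\tau^{5/8}\cE(t)^{1/2}\lesssim\cE(-t_0)^{1/2}+\int_{-t_0}^t|t'|^{\vartheta+5/8}\|g(t')\|_{k'}\,dt'.
\]
Finally, $\tau^\vartheta\|\pp v\|_k\lesssim\sup_{x_0}\cE^{1/2}$ and $\vartheta+\frac58\le\frac{19}8$.
\end{proof}

\section{Convergence through the Shock}\label{s:conv}
\subsection{Main result}
\begin{theorem}\label{t:main}
Assume {\rm(H1)--(H3)}. For small $\eps$, the equation $\cN_\eps(u^\eps)=0$ with the data \eqref{data} has a solution on $\R^d\times[-t_0,K\eps^{4/7}]$, and
\[
|u^\eps_t-\ua_t|+|Du^\eps-D\ua|\lesssim\eps^2\tau^{-5/2}.
\]
\end{theorem}
The proof occupies the next two subsections. We first deduce the results of the introduction.

\begin{proof}[Proof of Theorems A and B]
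By \eqref{reg}, $D_\rho\ua(x)-\nabla_\rho\ua(x+\frac\eps2\rho)=O(\eps^2\ell^{-5})=O(\eps^2\tau^{-5/2})$. So Theorem \ref{t:main} and \eqref{close} give the upper bound in Theorem A. In the region of Theorem B we have $\ell^2\approx\tau\approx\eps^{4/7}$, and that theorem follows from \eqref{lead}.

For the lower bound, \eqref{lead} and its partner give, near the origin and for $t\le0$,
\[
u^\eps_t-u_t=-\lambda(Z-z)\bb+O(\eps^2\tau^{-5/2}).
\]
Let $K_1\eps^{4/7}\le|t|\le t_1$, and take an atom within $O(\eps)$ of the point $X=0$, $y=0$. At $X=0$ we have $z=0$ and $z_X=1/T$. If $K_1$ is large and $t_1$ is small, Proposition \ref{p:P} gives $|Z-z|\gtrsim\eps^2|t|^{-3}$ at this atom, and this dominates the remainder.

Now let $|t|\le K_1\eps^{4/7}$. For no $T\le0$ do $U(\cdot,T)$ and $z(\cdot,T)$ agree on $[-1,1]$. Indeed, $z$ violates \eqref{PI2} at $X=0$ if $T<0$, and is not smooth if $T=0$. So $\max_{|X|\le1}|U-z|$ is bounded below on compact sets of $T\le0$. The atoms within $O(\eps)$ of $y=0$ become dense in the variable $h^{-6/7}X$. Hence ${\rm err}(t)\gtrsim\eps^{2/7}$.
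\end{proof}

\subsection{Improving the residual}
\begin{lemma}\label{l:it}
For every $N\ge2$ there is a smooth function $\bar u$ with the data \eqref{data} such that, for all $k$,
\[
\|\cN_\eps(\bar u)\|_k\lesssim(\eps^2\tau^{-7/2})^N,\qquad\|\pp(\bar u-\ua)\|_k\lesssim\eps^2\tau^{-5/2}.
\]
\end{lemma}
\begin{proof}
\emph{1. Linearisation error.} Let $t\le-\eps^{4/7}$. Call $u^\circ$ admissible if $\|\nabla(u^\circ-\ua)\|_k\lesssim\eps^2\tau^{-5/2}$ for all $k$. Since $\eps^2\tau^{-3}\le\eps^{2/7}$, \eqref{reg}, \eqref{close} and \eqref{sob} then give
\[
\tau^{[\gamma]}|\pp^\gamma\nabla(u^\circ-u)|\lesssim\eps^2\tau^{-3},\qquad\tau^{[\gamma]}|\pp^\gamma\nabla u^\circ|\lesssim\tau^{1/2}\quad(\gamma\ne0).
\]
In particular the stencils of $u^\circ$ stay in the domain of $V$. If $u^\circ$ and $u^\circ+v$ are admissible, then
\begin{equation}\label{tay}
\|\cN_\eps(u^\circ+v)-\cN_\eps(u^\circ)-\cL v\|_k\lesssim\eps^2\tau^{-9/2}\|\nabla v\|_{k+3}.
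\end{equation}
To see this, write the function on the left as an average, over $\tilde u$ between $u^\circ$ and $u^\circ+v$, of
\[
\dv\big((\C-D^2W(\nabla\tilde u))\nabla v\big)+\big(\cA_0'(\tilde u)-\cA_\eps'(\tilde u)\big)v.
\]
The first term is bounded by $\tau^{-3/2}\cdot\eps^2\tau^{-3}\|\nabla v\|_{k+1}$. By evenness in $s$, the second is $\eps^2$ times a bounded average of $\pp_s^2\cA_s'(\tilde u)v$. By Lemma \ref{l:exp}, this carries three derivatives distributed over $\nabla\tilde u$ and $\nabla v$, and each costs at most $\tau^{-3/2}$.

\emph{2. Iteration.} Put $u^{(1)}=\ua$ and $u^{(j+1)}=u^{(j)}+v_j$, where $\cL v_j=-\cN_\eps(u^{(j)})$. Choose the data of $v_1$ so that $u^{(2)}$ satisfies \eqref{data}; they are $O(\eps^2)$. For $j\ge2$ take zero data. We claim that, for all $k$,
\[
\|\cN_\eps(u^{(j)})\|_k\lesssim(\eps^2\tau^{-7/2})^j,\qquad\|\pp v_j\|_k\lesssim\tau(\eps^2\tau^{-7/2})^j.
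\]
For $j=1$ the first bound is \eqref{res2}. Given the first bound, the equation shows that all derivatives of $v_j$ at $t=-t_0$ are $O(\eps^{2j})$. The second bound then follows from Proposition \ref{p:lin}, because $\frac72j-\frac{19}8>1$. So $u^{(j+1)}$ is admissible, and \eqref{tay} gives the first bound for $j+1$.

\emph{3. Cut-off.} Let $v=v_1+\dots+v_{N-1}$. Integrate $v_t$ in time, and use \eqref{soby} at each earlier time with $R=\tau(t)$:
\[
\|v(t)\|_0\lesssim\tau^{-3/4}\Big(\eps^2+\int_{-t_0}^t|t'|^{3/4}\,\eps^2|t'|^{-5/2}dt'\Big)\lesssim\eps^2\tau^{-3/2}.
\]
With the bound on $\pp v$, this gives $\|v\|_k\lesssim\eps^2\tau^{-3/2}$. Put $\bar u=\ua+\zeta v$, where $\zeta$ is a fixed smooth function of $\eps^{-4/7}t$, equal to $1$ for $t\le-2\eps^{4/7}$ and to $0$ for $t\ge-\eps^{4/7}$.

For $t\le-2\eps^{4/7}$ we have $\bar u=u^{(N)}$. For later times $\eps^2\tau^{-7/2}\approx1$, so it suffices to show that the residual is bounded. This follows from \eqref{res2} and \eqref{tay}, because all three terms of $\cL(\zeta v)=\zeta\cL v+2\zeta_tv_t+\zeta_{tt}v$ are bounded in $\|\cdot\|_k$. The bound on $\pp(\zeta v)$ is immediate.
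\end{proof}

\subsection{Atomistic stability}
\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{1. Setup.} Take $\bar u$ from Lemma \ref{l:it}, with $N$ to be fixed, and let $g=\cN_\eps(\bar u)$. We seek $u^\eps=\bar u+e$, where $e$ has zero data. For fixed $\eps$ this is an ordinary differential equation in $C_b^k(\R^d)$. It can be continued as long as $De$ is uniformly small, since the derivatives of $e$ solve linear equations. Put
\[
Y(t)=|e_t|_6+|De|_6+\tau^{-1}|e|_6,
\]
and consider the maximal interval on which $Y\le\eps^{1/7}\tau^{1/2}$. Let $H=D^2V(Du^\eps)$. If $\eps$ is small, depending on $N$, then \eqref{reg}, \eqref{sob} and Lemma \ref{l:it} give
\begin{equation}\label{bg}
\tau^{[\gamma]}|\pp^\gamma D\bar u|\lesssim\tau^{1/2}\quad(0<|\gamma|\le7),\qquad|H_t|\lesssim\tau^{-1},
\end{equation}
with constants \emph{independent of $N$}. The same independence holds in Steps 2 and 3. Also, $H$ is uniformly close to $D^2V(F\cR)$ with $F=\nabla u(x,\min\{t,0\})$, so Lemma \ref{l:gar} applies.

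\emph{2. Error equation.} For spatial $\gamma$ with $|\gamma|\le6$, the function $w=\pp^\gamma e$ satisfies
\[
w_{tt}+D^*(HDw)=-\pp^\gamma g-D^*r_\gamma,\qquad r_\gamma=\pp^\gamma\big(DV(D\bar u+De)-DV(D\bar u)\big)-HDw,
\]
where $D^*$ is the $L^2$-adjoint of $D$. Expand $\nabla r_\gamma$ by the chain rule, using the mean value theorem for differences of derivatives of $V$. The term with $|\gamma|+1$ derivatives on $De$ cancels. Every remaining term contains a factor $\pp^\iota De$ with $|\iota|\le6$, and at least one further differentiated factor $D\bar u$ or $De$.

Estimate the highest derivative of $De$ in $L^2$. The other factors $De$ carry at most three derivatives, so \eqref{sob} and the assumption on $Y$ bound them as in \eqref{bg}. We gain $\tau^{1/2}$ from the further factor and lose at most $\tau^{-3/2}$ from $\nabla$. Since $D^*$ is an average of translates of first derivatives,
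\[
\tau^{[\gamma]}\|D^*r_\gamma\|_{L^2(B(x_0,\tau))}\lesssim\tau^{\vartheta-1}Y.
\]

\emph{3. Energy.} Take $\delta=1$ in $\chi$, and for large $M$ put
\[
\cE=\sum_{|\gamma|\le6}\tau^{2[\gamma]}\int\chi\Big(|\pp^\gamma e_t|^2+H[D\pp^\gamma e,D\pp^\gamma e]+M\tau^{-2}|\pp^\gamma e|^2\Big)dx.
\]
Since $\eps\ll\tau$, we have $|D\chi|\lesssim\chi/\tau$, and likewise for $\chi^{1/2}$. Lemma \ref{l:gar}, applied to $\chi^{1/2}\pp^\gamma e$, shows that $\sup_{x_0}\cE\approx\tau^{2\vartheta}Y^2$. Differentiate $\cE$ and move $D^*$ onto $\chi\,\pp^\gamma e_t$. The terms involving $D\chi$, $\chi_t$, $\tau_t$, $H_t$, $r_\gamma$ and $M$ are all $O(\tau^{2\vartheta-1}Y^2)$. Thus
\[
\cE'\lesssim\tau^{2\vartheta}\big(\tau^{-1}Y^2+Y|g|_6\big).
\]
Integrate, take the supremum over $x_0$, and apply Gronwall's inequality. Since $\int_{t'}^t\tau^{-1}\le\log(\tau(t')/\tau(t))+K+1$, there is $C_*$, independent of $N$, such that
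\[
Y(t)\lesssim\int_{-t_0}^t\Big(\frac{\tau(t')}{\tau(t)}\Big)^{C_*}|g(t')|_6\,dt'.
\]

\emph{4. Continuation.} Fix $N$ with $\frac72N>C_*+1$. Lemma \ref{l:it} gives
\[
Y\lesssim\tau(\eps^2\tau^{-7/2})^N\le\eps^2\tau^{-5/2}\le\eps^{2/7}\tau^{1/2}.
\]
For small $\eps$ this improves the assumption on $Y$, so the solution exists up to $t=K\eps^{4/7}$. The theorem follows from \eqref{sob} and Lemma \ref{l:it}.
\end{proof}

\section{Conclusion}
For stable motions that end in a nondegenerate shock, we have found the maximal time interval of the second-order Cauchy--Born estimate, the law by which the estimate degenerates, and the motion that replaces it. Our results are restricted to Bravais lattices with finite interaction range, and they take the continuum singularity (H2) as given. They reach any fixed multiple of $\eps^{4/7}$ beyond the shock. The behaviour of the crystal a macroscopic time later remains open.

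\appendix
\section{Estimates for the Painlev\'e Profile}\label{a:P}
\begin{lemma}\label{l:liou}
Let $a\ge0$ and $s\in\R$. A real solution on $\R$ of
\begin{equation}\label{aut}
s+aw+\tfrac16w^3+\tfrac1{24}(w'^2+2ww'')+\tfrac1{240}w''''=0
\end{equation}
with $w,\dots,w'''$ bounded is constant.
\end{lemma}
\begin{proof}
Let $\Phi=w'\big(s+aw+\frac16w^3+\frac1{12}ww''-\frac1{72}w'^2\big)+\frac1{240}w''w'''$. Multiplying \eqref{aut} by $w''$ gives
\[
\Phi'=aw'^2+\tfrac12(ww')^2+\tfrac1{12}ww'w'''+\tfrac1{240}w'''^2\ge c\,w'''^2,
\]
because $\frac1{144}<\frac1{120}$. Since $\Phi$ is bounded, $w'''\in L^2$. So every limit of translates of $w$ at $\pm\infty$ is a bounded polynomial, hence a constant. Then $\Phi\to0$ at both ends. Thus $\Phi'=0$, and $w$ itself is a bounded polynomial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:P}]
If $\bar c$ is small, then on $\{T\le\bar c|X|^{2/3}\}$ the root $z$ is unique and $J\approx L^2$. Moreover, with $z_0=z/L$ and $J_0=J/L^2$,
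\begin{equation}\label{symb}
J_0-\tfrac1{12}z_0k^2+\tfrac1{240}k^4\gtrsim1+k^4\qquad(k\in\R),
\end{equation}
again because $\frac1{144}<\frac1{120}$.

\emph{1. A universal bound.} Let $M=\sum_{j\le3}|\pp_X^jU|^{1/(j+2)}$. We claim that $M\lesssim(1+L)^{1/2}$ on $\R^2$, and use a doubling argument as in \cite{PQS}. Suppose that $M\ge i(1+L)^{1/2}$ at points $(X_i,T_i)$, $i\to\infty$. Let $X_i'$ maximise $(1-|X-X_i|)M(X,T_i)$ on $|X-X_i|\le1$, and put $M_i=M(X_i',T_i)$. The functions $M_i^{-2}U(X_i'+\xi/M_i,T_i)$ and their first three derivatives are uniformly bounded on $|\xi|\le i/2$. A subsequence converges in $C^3_{\rm loc}$ to a solution of \eqref{aut} with $s=a=0$ whose $3$-jet at $0$ is not zero. This contradicts Lemma \ref{l:liou}.

\emph{2. Closeness to $z$.} Let $L_i\to\infty$ and $\limsup T_i/L_i^2\le0$. By Step 1, a subsequence of $L_i^{-1}U(X_i+\xi L_i^{-1/2},T_i)$ converges in $C^3_{\rm loc}$ to a solution of \eqref{aut} with $a\ge0$ and bounded derivatives. By Lemma \ref{l:liou}, the limit is the constant $\lim z/L_i$. So for every $\delta>0$ there are $c_0\le\bar c/2$ and $L_0$ such that
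\[
|U-z|\le\delta L,\qquad|\pp_X^jU|\le\delta L^{1+j/2}\quad(j=1,2,3)
\]
whenever $T\le2c_0|X|^{2/3}$ and $L\ge L_0/2$.

\emph{3. Expansion.} Give $X$ and $T$ the weights $3$ and $2$. Solving \eqref{PI2} recursively, dividing by $J$ at each step, gives smooth homogeneous functions $z_j$ of weight $1-7j$, with $z_1=-(z_X^2+2zz_{XX})/(24J)$. The sum $z^{[N]}=z+z_1+\dots+z_N$ solves \eqref{PI2} up to $O(L^{3-7(N+1)})$.

Fix $(X_0,T)\in\Omega$, and let $L,z_0,J_0$ refer to this point. Put
\[
q(\xi)=L^{-1}(U-z^{[N]})(X_0+\xi L^{-1/2},T),\qquad|\xi|\le R:=c_1L^{7/2},
\]
with $c_1$ small. By Step 2, for large $L$,
\[
\big|J_0q+\tfrac1{12}z_0q''+\tfrac1{240}q''''\big|\le C(\delta+c_1)(|q|+|q'|+|q''|)+C_NL^{-7(N+1)}.
\]
By \eqref{symb}, the Green's function of the operator on the left and its first three derivatives are $O(e^{-2c|\xi|})$, with $c>0$ uniform in $(X_0,T)$. Let $\zeta$ be a cut-off equal to $1$ on $|\xi|\le R/2$ and supported in $|\xi|<R$, and let $m=\sup e^{-c|\xi|}\sum_{j\le3}|(\zeta q)^{(j)}|$. Convolution with the Green's function gives
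\[
m\le C(\delta+c_1)m+C_NL^{-7(N+1)}+Ce^{-cR/2}.
\]
Fix $\delta$ and $c_1$ so that the first term is absorbed. Then
\[
|\pp_X^j(U-z^{[N]})|\lesssim L^{1+j/2-7(N+1)}
\]
for $j\le3$, and for all $j$ by differentiating the equation. For bounded $L$ this is trivial. Taking $N$ large proves the proposition for $k=0$. The $T$-derivatives follow by induction from \eqref{KdV} and $z_T=-zz_X$.
\end{proof}

\section{Examples of Nondegenerate Shocks}\label{a:ex}
The construction below uses Alinhac's blow-up system \cite{Al1}. It applies to pressure and shear waves alike.

\begin{proposition}
Let $V$ be analytic near $F_*\cR$, and let $F_*$ satisfy the conditions in {\rm(H1)}. Let $\lambda^2$ be a simple eigenvalue of $\sA$, with eigenvector $p$, such that $p\cdot\sB p\ne0$ and $D^3W(F_*)[p\otimes e_1]^3\ne0$. Then, for some $t_0>0$, there is a solution of \eqref{CB} that satisfies {\rm(H1)--(H3)} with this $F_*$ and this $\lambda>0$.
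\end{proposition}
\begin{proof}
Write \eqref{CB} as $w_t+\sum A_j(w)\pp_jw=0$ for $w=(v,F)=\pp u$. Near $w=(0,F_*)$ and $\xi=e_1$, the matrix $A=\sum\xi_jA_j$ has a simple analytic eigenvalue $\lambda(w,\xi)$, with left and right eigenvectors $l,r$. The condition on $D^3W$ says that $r\cdot\nabla_w\lambda\ne0$. Put $\xi=(1,-\nabla_y\varphi)$ and $\mathcal D=\pp_t+\sum_{j\ge2}A_j\pp_j$, and consider
\[
\varphi_t=\lambda(\hat w,\xi),\qquad l\cdot\mathcal D\hat w=0,\qquad\Pi\big((A-\lambda)\hat w_\alpha+\varphi_\alpha\mathcal D\hat w\big)=0,
\]
where $\Pi$ projects along $r$ onto the range of $A-\lambda$, both taken at the base point. Where $\varphi_\alpha>0$, a solution of this system gives a solution $w(\varphi,y,t)=\hat w$ of the original one.

A planar solution is $\varphi=\frac16\alpha^3+(\lambda-\alpha)t$, $\hat w=\bar w(\alpha)$, where $\bar w$ is the integral curve of $r$ parametrised by $\lambda(\bar w,e_1)=\lambda-\alpha$. For $d=1$ this is the required local solution.

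For $d\ge2$, note that $\Gamma=\{t+\alpha=0\}$ is noncharacteristic at the origin. On $\Gamma$, add $\delta\alpha|y|^2$ to $\varphi$. Keep the planar values of $u-F_*x$ and $Fe_1$ as functions of $(\alpha,y)$, and determine the other components of $\hat w$ from $du=v\,dt+F\,dx$ on $\Gamma$. This changes the data for $\hat w$ only at third order. The Cauchy--Kovalevskaya theorem gives an analytic solution with the same $2$-jet as the planar one. By the equation for $\varphi_t$, the cubic part of $\varphi$ changes by $\delta\alpha|y-(t+\alpha)c|^2$, where $c=(\pp_{\xi_j}\lambda)_{j\ge2}$. For small $\delta>0$ it follows that $\nabla^2_{\alpha,y}\varphi_\alpha(0)>0$.

The closed form $d(v\,dt+F\,dx)$ vanishes when restricted to $\Gamma$. For $t<0$, the equation $F_t=\nabla v$ says that its contraction with $\pp_t$, at fixed $x$, is zero. This vector field is transversal to $\Gamma$. So the form vanishes on an open set, and by analyticity it vanishes identically. Hence $w=\pp u$ for a local solution $u$ with the properties required near the origin in (H2).

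To extend $u$, take $R$ small. Choose smooth data at $t=0$ that agree with those of $u$ on $R\le|x|\le2R$, are affine for large $|x|$, and have gradient close to $F_*$ everywhere. Solve backwards for a time $t_0\ll R$. The system is symmetrisable near $F_*$, so by finite speed of propagation this solution agrees with $u$ near $|x|=\frac32R$. Glue the two there.
\end{proof}

\end{document}
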